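\documentclass[11pt,a4paper]{amsart}
\usepackage{mathrsfs,amssymb,enumitem}
\theoremstyle{plain}
\newtheorem{prop}{Proposition}
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{question}[prop]{Question}
\newtheorem{thmintro}{Theorem}
\renewcommand{\thethmintro}{\Alph{thmintro}}
\theoremstyle{definition}
\newtheorem{rem}[prop]{Remark}
\newcommand{\ro}{\varrho}
\newcommand{\fhi}{\varphi}
\newcommand{\eps}{\varepsilon}
\newcommand{\se}{\subseteq}
\newcommand{\wt}{\widetilde}
\newcommand{\inv}{^{-1}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\NN}{\mathbf{N}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\RR}{\mathbf{R}}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\sF}{\mathscr{F}}
\newcommand{\sG}{\mathscr{G}}
\newcommand{\sR}{\mathscr{R}}
\newcommand{\sS}{\mathscr{S}}
\newcommand{\sT}{\mathscr{T}}

\begin{document}
\title[The von Neumann problem without invariant measure]{The von Neumann problem\\ without invariant measure}
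\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that an ergodic non-singular equivalence relation is non-amenable if and only if its Bernoulli extension contains a free, ergodic and non-amenable action of the free group $F_2$. This removes the invariant measure from the theorems of Gaboriau--Lyons and of Bowen--Hoff--Ioana. We also find a non-amenable treeable subrelation with the same Krieger flow as the given relation.

The result cannot be reached by passing to a measure-preserving subrelation: we construct a non-amenable action of $F_2$ whose measure-preserving subrelations are all amenable, even after taking the product with any other action.

As a consequence, the theorem of Gheysens--Monod on tychomorphisms extends from locally compact groups to their non-amenable actions.
\end{abstract}
\maketitle

\tableofcontents

\section{Introduction}
Let $\sR$ be a Borel equivalence relation with countable classes on a standard probability space $(X,\mu)$. We assume only that $\sR$ is \emph{non-singular}, which means that the saturation of a null set is null. Such a relation is \emph{amenable} if, up to a null set, it is an increasing union of Borel subrelations with finite classes. By the theorem of Connes--Feldman--Weiss~\cite{CFW}, this agrees with Zimmer's fixed point definition~\cite{Zimmer}.

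Is a free group always to blame when amenability fails? For groups, this question of von Neumann and Day has a negative answer. Gaboriau and Lyons~\cite{GL} discovered that the answer becomes positive once randomness is allowed. Their theorem was extended to locally compact groups by Gheysens--Monod~\cite{GM} and to relations preserving a probability measure by Bowen--Hoff--Ioana~\cite{BHI}. For a relation, the randomness is supplied by the \emph{Bernoulli extension} $\wt\sR$ on $(\wt X,\wt\mu)$. A point of $\wt X$ is a point $x\in X$ together with a labelling of its class $[x]$ by independent uniform elements of $[0,1]$. The relation $\wt\sR$ moves $x$ within its class and keeps the labelling.

These results rest on an invariant measure, whereas Zimmer's amenability is at its richest when there is none. In that case the question must be asked with some care. The free group $F_2$ acts on its boundary ergodically and essentially freely, but amenably. We should therefore look for an action of $F_2$ that is itself non-amenable. Our main result provides one in full generality.

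\begin{thmintro}\label{thm:main}
Let $\sR$ be an ergodic non-singular countable Borel equivalence relation on $(X,\mu)$. Suppose that $\sR$ is not amenable.
\begin{enumerate}[label=(\roman*)]
\item On some non-null subset of $\wt X$, there is a treeable subrelation of $\wt\sR$ which is ergodic, is non-amenable and has the same associated flow as $\sR$.\label{pt:tree}
\item The relation $\wt\sR$ contains the orbits of an essentially free, ergodic and non-amenable action of $F_2$ on $\wt X$.\label{pt:free}
\end{enumerate}
\end{thmintro}

\noindent
(Each conclusion characterizes non-amenability, since amenability passes from $\sR$ to $\wt\sR$ and to its subrelations. The associated flow, recalled in Section~\ref{sec:erg}, is Krieger's invariant~\cite{Krieger}. It determines the parameter $\lambda$ of a relation of type $\mathrm{III}_\lambda$.)

\medskip
One might hope to find inside $\wt\sR$ a non-amenable subrelation with an invariant measure and then to quote~\cite{BHI}. Such a subrelation is indeed available in type $\mathrm{III}_\lambda$ for $\lambda<1$. Our second result shows that in general there is none.

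\begin{thmintro}\label{thm:ex}
There is an essentially free, ergodic and non-amenable non-singular $F_2$-space $X$ with the following property.

Let $\Omega$ be any non-singular $F_2$-space and let $\sS$ be a subrelation of the orbit relation of $X\times\Omega$, defined on any Borel subset. If $\sS$ preserves a $\sigma$-finite measure in the given measure class, then $\sS$ is amenable.
\end{thmintro}

\noindent
(The Bernoulli extension is the case $\Omega=[0,1]^{F_2}$.)

\subsection*{Outline of the proof}
The arguments of~\cite{GL,GM,BHI} use cost and Hjorth's lemma on attained cost, neither of which is available here. Much has been learnt about trees in the non-singular setting; see~\cite{Tserunyan,TTD,Poulin}. Closest to our problem, Chen--Terlov--Tserunyan~\cite{CTT} construct a non-amenable subforest in any graph whose components have at least three non-vanishing ends, and Terlov--Tim\'ar~\cite{TT} relate weighted amenability to percolation. We shall start from a bare equivalence relation.

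The first observation is that the Radon--Nikod\'ym cocycle of a stationary random walk of length $n$ has only $O(n)$ orders of magnitude at its disposal, whereas non-amenability makes the norm of that walk exponentially small. We can thus afford to discard every transition that distorts the measure by more than a factor two. What remains is a kernel of small norm and large mass.

Next, we percolate along this kernel and erase all cycles. Counting cycles by means of an operator norm is a familiar device, compare~\cite{BS,PSN,Thom}. It leaves a forest whose degree is large enough to outweigh the distortion of the measure.

It remains to prove ergodicity. This is a form of the indistinguishability of clusters, due to Lyons--Schramm~\cite{LS} for unimodular graphs and to Tang~\cite{Tang} for heavy clusters. We give a short averaging argument which works directly in the Maharam extension and therefore also computes the flow. Finally, a theorem of Tserunyan~\cite{Tserunyan} lets us extract two free ergodic generators from the forest.

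\subsection*{An application to locally compact groups}
Theorem~B of~\cite{GM} provides a \emph{tychomorphism} from $F_2$ to any non-amenable locally compact second countable group. This is a random substitute for a discrete free subgroup. We obtain a version for actions.

\begin{thmintro}\label{thm:lc}
Let $G$ be a locally compact second countable group with an ergodic non-amenable non-singular action on $(X,\mu)$.

There exist an essentially free, ergodic and non-amenable non-singular $F_2$-space $(Y,\nu)$, a Borel map $\psi\colon Y\to X$ with $\psi_*\nu=\mu$, a Borel cocycle $\alpha\colon F_2\times Y\to G$ and an identity neighbourhood $U\se G$ such that
$$\psi(\gamma y)=\alpha(\gamma,y)\psi(y)\quad\text{and}\quad\alpha(\gamma,y)\notin U$$
for all $\gamma\neq 1$ and almost all $y$. If $G$ is unimodular and preserves $\mu$, then $F_2$ preserves $\nu$.
\end{thmintro}

The theorem of~\cite{GM} follows from the case where $X$ is a point; see Remark~\ref{rem:tycho}.

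\section{Kernels of small norm}\label{sec:kernels}
Invariant null sets will be discarded without comment. The Radon--Nikod\'ym cocycle $w\colon\sR\to(0,\infty)$ satisfies $w(x,y)w(y,z)=w(x,z)$ and is characterized by the mass transport identity
\begin{equation}\label{eq:MT}
\int\sum_{y\in[x]}F(x,y)\dd\mu(x)=\int\sum_{y\in[x]}F(y,x)\,w(x,y)\dd\mu(x)
\end{equation}
for Borel $F\geq 0$. We regard $w(x,\cdot)$ as a \emph{weight} on $[x]$. Up to scale, it depends only on the class. A \emph{graph} is a symmetric irreflexive Borel subset of $\sR$. We call it amenable or ergodic if the relation that it generates is so. A relation is \emph{treeable} if it is generated by an acyclic graph.

\begin{lem}\label{lem:degree}
Let $\sT$ be a graph on a Borel set $C\se X$ such that $w\leq L$ on $\sT$.
\begin{enumerate}[label=(\roman*)]
\item Suppose that each edge is assigned, in a Borel way, to at least one of its endpoints, and that no vertex receives more than $k$ edges. Then $\int_C\deg_\sT\dd\mu\leq k(1+L)\mu(C)$.\label{pt:assign}
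\item If $\sT$ is acyclic and amenable, then $\int_C\deg_\sT\dd\mu\leq(1+L)\mu(C)$.\label{pt:acyclic}
\end{enumerate}
\end{lem}

\begin{proof}
Let $F(x,y)=1$ if $\{x,y\}$ is an edge assigned to $x$, and $F(x,y)=0$ otherwise. Then $\deg_\sT(x)\leq\sum_yF(x,y)+\sum_yF(y,x)$. Since $w\geq 1/L$ on $\sT$, the first point follows from~\eqref{eq:MT}. A forest with finite components admits an assignment with $k=1$: choose a root in each component and assign each edge to the endpoint further from the root. The second point follows by monotone convergence.
\end{proof}

A \emph{kernel} is a Borel map $p\colon\sR\to[0,\infty)$. We write $\|p\|$ for the essential supremum over $x$ of the norm of $p$ as an operator on $\ell^2([x])$. We stress that this space is taken with respect to the \emph{counting measure}. Decreasing a kernel does not increase its norm. A Markov kernel $p$ is \emph{reversible} if $p(x,y)=w(x,y)p(y,x)$. In that case $\mu$ is stationary, by~\eqref{eq:MT}, and
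$$\widehat p(x,y)=p(x,y)\,w(x,y)^{-1/2}$$
is symmetric. On each class, $\widehat p$ is unitarily equivalent to $p$ acting on the weighted $\ell^2$-space. Any graph with degrees at most $d$ carries a reversible \emph{Metropolis kernel}, which jumps from $x$ to a neighbour $y$ with probability $\min(1,w(x,y))/2d$ and otherwise stays at $x$.

The next lemma is a form of Kaimanovich's isoperimetric criterion~\cite{Kaimanovich}. We include the proof for convenience.

\begin{lem}\label{lem:Kesten}
Suppose that $\sR$ is not amenable. There is a non-null set $A\se X$ and a graph on $A$, of bounded degree and on which $w$ is bounded, whose Metropolis kernel $p$ satisfies $\|\widehat p\|<1$.
\end{lem}

\begin{proof}
By~\cite{FM}, $\sR$ is the increasing union of a sequence of relations generated by graphs of bounded degree on which $w$ is bounded. Amenability is stable under increasing unions, so one of these graphs is not amenable. Fix it, and let $d$ and $L$ bound its degrees and $w$ respectively.

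Given $h>0$, call a pair $(U,V)$ of disjoint Borel sets \emph{good} if the graph induced on $U$ has finite components, all neighbours of $U$ lie in $U\cup V$, and $\mu(V)\leq h\mu(U)$. If a good pair is contained termwise in another, the components of the first remain components of the second. Hence increasing unions of sequences of good pairs are good, and there is a good pair $(U_h,V_h)$ which has no good enlargement with larger $\mu(U)$. Let $A_h$ be the complement of $U_h\cup V_h$.

For a finite subset $F\se A_h$ of a class, let $\partial F$ be the set of its neighbours in $A_h\setminus F$. Call $F$ \emph{bad} if the weight of $\partial F$ is less than $h$ times the weight of $F$. We claim that the union of the bad sets is null. By~\cite[Lemma~7.3]{KM}, the bad sets can be split into countably many Borel families, in each of which the sets $F\cup\partial F$ are pairwise disjoint. If the claim fails, one of these families has a non-null union $U'$. The union $V'$ of the corresponding boundaries satisfies $\mu(V')\leq h\mu(U')$ by~\eqref{eq:MT}. Then $(U_h\cup U',V_h\cup V')$ is good, which contradicts maximality.

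Some $A_h$ is non-null. Otherwise, by Borel--Cantelli, the sets $\bigcap_{n\geq m}U_{2^{-n}}$ would increase to a conull set. As each of them induces a graph with finite components, our graph would be amenable.

Let $A$ be such a set $A_h$ with the saturation of the bad sets removed, and let $p$ be the Metropolis kernel of the induced graph. For a finite subset $F$ of a class of $A$, the total conductance of the edges leaving $F$ is at least $1/(2dL)$ times the weight of $\partial F$. Hence it is at least $h/(2dL)$ times the weight of $F$. Cheeger's inequality for reversible Markov chains~\cite[\S6.2]{LP} gives $\|\widehat p\|<1$.
\end{proof}

\begin{prop}\label{prop:kernel}
Suppose that $\sR$ is not amenable and let $D>0$. There is a symmetric kernel $a$, whose support $\sG$ is a graph of bounded degree, such that
$$\tfrac12\leq w\leq 2\ \text{ on }\sG,\qquad\|a\|\leq\tfrac14,\qquad\int\sum_ya(x,y)\dd\mu(x)\geq D.$$
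\end{prop}

\begin{proof}
Take $A$ and $p$ from Lemma~\ref{lem:Kesten} and set $\ro=\|\widehat p\|$. Let $(x_j)$ be the Markov chain with kernel $p$, started from the normalized restriction of $\mu$ to $A$. By reversibility, $x_0$ and $x_{2n}$ are independent and identically distributed given $x_n$. Since $w$ is bounded on the support of $p$, the possible values of $\log_2w(x_n,x_0)$ are covered by at most $\kappa n$ disjoint intervals of length one, where $\kappa$ does not depend on $n\geq 1$. By the Cauchy--Schwarz inequality, $\log_2w(x_n,x_0)$ and $\log_2w(x_n,x_{2n})$ fall into the same interval with probability at least $1/(\kappa n)$. When they do, $1/2\leq w(x_0,x_{2n})\leq 2$.

Define $a(x,y)=\widehat p^{\,2n}(x,y)/(4\ro^{2n})$ if $x,y\in A$ are distinct and $1/2\leq w(x,y)\leq 2$, and $a(x,y)=0$ otherwise. This kernel has all the required properties except possibly the last. We have $\widehat p^{\,2n}=p^{2n}w^{-1/2}$, and the diagonal entries of this kernel are at most $\ro^{2n}$. Therefore
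$$\int\sum_ya(x,y)\dd\mu(x)\geq\frac{\mu(A)}{4\sqrt2\,\kappa n\,\ro^{2n}}-\frac14,$$
which exceeds $D$ for large $n$.
\end{proof}

\section{A random forest}\label{sec:forest}
In this section and the next, $\sR$ is as in Theorem~\ref{thm:main}. In particular $\mu$ has no atoms and the classes are infinite. Fix $a$ and $\sG$ as in Proposition~\ref{prop:kernel} with $D=13$. Choose Borel involutions $g_0=\mathrm{id},g_1,g_2,\dots$ of $X$ whose graphs have union $\sR$, see~\cite{FM}. Put $q(x,x)=0$ and
$$q(x,y)=a(x,y)+\sum_{k\geq 1\,:\,g_kx=y}2^{-k-2}\qquad(x\neq y).$$
The kernel $q$ is symmetric, is positive off the diagonal and satisfies $\|q\|\leq 1/2$. In particular $q\leq 1/2$. The added term will be needed only for ergodicity.

\medskip
We now recode the Bernoulli extension. Each label can be split into a sequence of independent labels, and each point can enumerate its class in a Borel way. We may thus assume that the labels are indexed by $[x]\times[x]$. Fix a Borel linear order on $X$. For $y<y'$, split the label of $(y,y')$ into a bit, equal to $1$ with probability $q(y,y')$, and an independent uniform variable. A point of $\wt X$ becomes a triple
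$$z=(x,\omega,\xi).$$
Here $\omega$ is a random graph on $[x]$ in which the edges $\{y,y'\}$ are \emph{open} independently with probability $q(y,y')$, and $\xi$ is an independent uniform labelling of $[x]\times[x]$. We denote by $\PP_x$ the law of $(\omega,\xi)$, which depends only on $[x]$. The $\wt\sR$-class of $z$ is identified with $[x]$, and the Radon--Nikod\'ym cocycle of $\wt\sR$ is again $w$.

Summing over simple paths gives
\begin{equation}\label{eq:connect}
\PP_x(x\text{ and }y\text{ are connected in }\omega)\leq\sum_{n\geq 1}q^n(x,y)\qquad(y\neq x).
\end{equation}
The right-hand side is square-summable in $y$, because $\|q\|<1$.

Let $\sF$ be the graph on $\wt X$ formed by the open edges that lie on no cycle of $\omega$. It is acyclic. Let $\sT\se\sF$ consist of the edges of $\sF$ that belong to $\sG$. Remove from $\sT$ all vertices of degree at most four, and repeat this operation indefinitely. The set $C\se\wt X$ of vertices that are never removed is the \emph{core}. As $\sT$ has bounded degree, each vertex of the induced graph $\sT_C$ has degree at least five.

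\begin{prop}\label{prop:core}
The core is non-null and $\sT_C$ is not amenable.
\end{prop}

\begin{proof}
Summing over simple cycles, the expected number of open edges at $x$ that lie on a cycle is at most
$$\sum_{n\geq 3}q^n(x,x)\leq\sum_{n\geq 3}2^{-n}=\tfrac14.$$
Since $q\geq a$, it follows that $\int\deg_\sT\dd\wt\mu\geq 13-1/4$.

Suppose that $C$ is null. Assign each edge of $\sT$ to the endpoint that is removed first, and to both in case of a tie. No vertex receives more than four edges. Lemma~\ref{lem:degree}\ref{pt:assign} with $L=2$ then bounds the above integral by $12$, a contradiction. If $\sT_C$ were amenable, Lemma~\ref{lem:degree}\ref{pt:acyclic} would give $5\wt\mu(C)\leq 3\wt\mu(C)$.
\end{proof}

Let $Y\se\wt X$ be the union of the components of $\sF$ that meet $C$, and let $\sS$ be the relation generated by $\sF$ on $Y$. It is treeable and non-amenable.

\section{Ergodicity and the associated flow}\label{sec:erg}
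Write $c=\log w$. The \emph{Maharam extension} $\sR^\sharp$ is the relation on $X\times\RR$ that relates $(x,t)$ to $(y,t+c(x,y))$ for $y\in[x]$. It is non-singular for the product of $\mu$ with Lebesgue measure. The \emph{associated flow} of $\sR$ is the translation action of $\RR$ on the algebra of $\sR^\sharp$-invariant sets modulo null sets. Its fixed points are the $\sR$-invariant sets. We use the same notation for $\wt\sR$ and $\sS$.

We shall need Maharam's recurrence theorem~\cite{Maharam,Schmidt}. Since $\sR$ is ergodic and $\mu$ has no atoms, almost every $\sR^\sharp$-class that meets a given Borel set meets it infinitely often.

A function on $\wt X\times\RR$, or a subset, is \emph{$N$-local} if it depends only on $x$, on $t$ and on the coordinates of $(\omega,\xi)$ indexed by pairs of elements of $\{g_0x,\dots,g_Nx\}$. It is \emph{local} if this holds for some $N$. Notice that a given point belongs to $\{g_0y,\dots,g_Ny\}$ for only finitely many $y$.

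Given $z=(x,\omega,\xi)$, call $y\in[x]$ \emph{remote} from $z$ if $(x,y)\notin\sG$ and $y$ is not connected to $x$ in $\omega$. In that case, let $z^y$ be obtained from $z$ by opening the edge $\{x,y\}$. This creates no cycle. Therefore \emph{$\sF$ gains exactly the edge $\{x,y\}$, while $\sT$ and the core are unchanged}.

\begin{lem}\label{lem:insert}
Let $W\se Y\times\RR$ be an $\sS^\sharp$-invariant Borel set. For almost every $(z,t)\in C\times\RR$ and every $y$ remote from $z$, we have $\one_W(z^y,t)=\one_W(z,t)$.
\end{lem}

\begin{proof}
Let $(z_n)_{n\in\ZZ}$ be the stationary Metropolis chain of $\sT_C$. We first establish two of its properties.

The chain is transient on each component. Indeed, the component of $z$ contains a tree rooted at $z$ in which each vertex has four children. For the weight $w(z,\cdot)$, the edges of generation $n$ have conductance at least a constant times $2^{-n}$. The unit flow that splits evenly at each vertex thus has energy at most a constant times $\sum_n4^n\,16^{-n}\,2^n$, which is finite.

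On the other hand, the cocycle $c(z_0,z_n)$ is recurrent. Its increments are bounded, so Birkhoff's theorem shows that $c(z_0,z_n)/n$ and $c(z_0,z_{-n})/n$ converge almost surely to opposite limits $\theta$ and $-\theta$. Given $z_0$, these limits are independent and identically distributed, by reversibility. Hence $\theta=0$. Atkinson's theorem~\cite{Atkinson} states that an integrable real cocycle of mean zero over an ergodic transformation is recurrent. Applying it to the ergodic components of the shift, we find that the corresponding skew product with $\RR$ is conservative.

Fix a bounded interval $I$. By conservativity, the chain $(z_n,t+c(z_0,z_n))$ returns to $C\times I$ from almost every starting point in that set. Moreover its first return kernel $K$ preserves the restriction of $\wt\mu\otimes\mathrm{Leb}$. Thus $K$ is a contraction of $L^1(C\times I)$, and $K\one_W=\one_W$ on $C\times I$.

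Now fix $k\geq 1$. Let $Z$ be the set of $(z,t)\in C\times I$ such that $y=g_kx$ is remote from $z$, and define $\sigma\colon Z\to C\times I$ by $\sigma(z,t)=(z^y,t)$. Since $q(x,g_kx)\geq 2^{-k-2}$, we have
$$\|f\circ\sigma\|_{L^1(Z)}\leq 2^{k+2}\|f\|_{L^1(C\times I)}$$
for all $f$. The chains started at $(z,t)$ and at $\sigma(z,t)$ have the same law as processes in $[x]\times\RR$, because $\sT_C$ is the same in both configurations. If $f$ is bounded and local, opening one edge affects its values above finitely many points of $[x]$ only. By transience, $(K^nf)\circ\sigma-K^nf$ tends to zero almost everywhere on $Z$, hence in $L^1(Z)$. Writing $\one_W=K^n(\one_W-f)+K^nf$ and letting $n\to\infty$, we obtain
$$\|\one_W\circ\sigma-\one_W\|_{L^1(Z)}\leq(1+2^{k+2})\,\|\one_W-f\|_{L^1(C\times I)}.$$
By martingale convergence, the right-hand side can be made arbitrarily small. As $k$ and $I$ were arbitrary, the lemma follows.
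\end{proof}

For a Borel set $B\se\wt X\times\RR$, write $\PP_{x,t}(B)$ for the $\PP_x$-measure of its fibre above $(x,t)$. The \emph{shadow} of $B$ is the $\sR^\sharp$-saturation of $\{(x,t):\PP_{x,t}(B)>0\}$.

\begin{lem}\label{lem:mix}
Let $B_1,B_2\se\wt X\times\RR$ be Borel sets whose shadows have a non-null intersection. Then for a non-null set of points $(x,\omega,\xi,t)\in B_1$ there is a remote $y$ such that $(y,\omega,\xi,t+c(x,y))\in B_2$.
\end{lem}

\begin{proof}
Let $B_i^N$ be the $N$-local set on which the conditional probability of $B_i$ given the $N$-local data exceeds $1/2$. By martingale convergence, $\PP_{x,t}(B_i\triangle B_i^N)\to 0$ for all $(x,t)$. We can therefore choose $0<\delta<1$, and then $N$, so that the saturations of the two sets
$$X_i=\big\{(x,t):\PP_{x,t}(B_i)>\delta\ \text{ and }\ \PP_{x,t}(B_i\triangle B_i^N)<\delta^2/10\big\}$$
have a non-null intersection. By recurrence, for a non-null set of $(x,t)\in X_1$ there are infinitely many $y\in[x]$ with $(y,t+c(x,y))\in X_2$.

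Fix such a point $(x,t)$. All but finitely many of these $y$ have the following three properties. The pair $(x,y)$ is not in $\sG$. The probability in~\eqref{eq:connect} is less than $\delta^2/10$. The sets $\{g_0x,\dots,g_Nx\}$ and $\{g_0y,\dots,g_Ny\}$ are disjoint, so that $N$-local events at $x$ and at $y$ are independent. For such a $y$, the desired event has $\PP_x$-probability at least $(9\delta/10)^2-3\delta^2/10>0$.
\end{proof}

In particular $\wt\sR$ is ergodic. Indeed, if $B\se\wt X$ is non-null, then the shadow of $B\times\RR$ is conull.

\begin{prop}\label{prop:flow}
Pulling back along $Y\times\RR\to X\times\RR$ is an isomorphism between the associated flows of $\sR$ and of $\sS$. In particular, $\sS$ is ergodic.
\end{prop}

\begin{proof}
The pull-back commutes with translations. It is injective because the $\wt\sR$-saturation of $Y$ is conull. For surjectivity, let $W\se Y\times\RR$ be an $\sS^\sharp$-invariant Borel set and put
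$$B_1=(C\times\RR)\cap W,\qquad B_2=(C\times\RR)\setminus W.$$
Suppose that their shadows have a non-null intersection. Lemma~\ref{lem:mix} provides mutually remote points $(x,\omega,\xi,t)\in B_1$ and $(y,\omega,\xi,t+c(x,y))\in B_2$. By non-singularity, we can take both outside the exceptional set of Lemma~\ref{lem:insert}. After opening $\{x,y\}$, the first point is then still in $W$ and the second is still outside $W$. But they have become $\sS^\sharp$-equivalent, which is absurd.

The two shadows are therefore essentially disjoint. Hence $W$ agrees almost everywhere on $C\times\RR$ with the pull-back of the shadow of $B_1$. By invariance, the same holds on $Y\times\RR$.
\end{proof}

\section{Proofs of Theorems~\ref{thm:main} and~\ref{thm:lc}}\label{sec:main}
Propositions~\ref{prop:core} and~\ref{prop:flow} establish Theorem~\ref{thm:main}\ref{pt:tree}. To pass from a forest to an action, we use the following result. Its measure-preserving case is due to Tucker-Drob.

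\begin{thm}[Tserunyan~\cite{Tserunyan}]\label{thm:Ts}
Every ergodic non-singular locally countable Borel graph on a standard probability space has an ergodic hyperfinite Borel subgraph on the same space.\qed
\end{thm}

Non-amenability will come from a standard boundary argument; compare~\cite{Adams,HV}.

\begin{lem}\label{lem:two}
Let $F_2=\langle\beta_1,\beta_2\rangle$ act non-singularly on a standard probability space without atoms. If both $\beta_i$ are ergodic, then the action is not amenable.
\end{lem}

\begin{proof}
Otherwise there is an equivariant measurable map $z\mapsto\eta_z$ to the probability measures on $\partial F_2$, see~\cite{Zimmer}. Let $Q\se\partial F_2$ be the set of infinite reduced words that begin with $\beta_2^{\pm1}$. The sets $\beta_1^nQ$, for $n\in\ZZ$, partition the complement of $\{\beta_1^{\pm\infty}\}$. Thus $f(z)=\eta_z(Q)$ satisfies $\sum_nf(\beta_1^nz)\leq 1$. An ergodic transformation of a space without atoms is conservative, so $f$ vanishes almost everywhere. Hence almost every $\eta_z$ is carried by $\{\beta_1^{\pm\infty}\}$. By symmetry it is also carried by the disjoint set $\{\beta_2^{\pm\infty}\}$, a contradiction.
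\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}\ref{pt:free}]
Theorem~\ref{thm:Ts} gives an ergodic amenable subgraph $\sF_0$ of $\sF$ on $Y$. Let $\sS_0$ be the relation that it generates. Since $\sS$ is not amenable, $\sF_0$ differs from $\sF$ on a non-null subset of $Y$. There is thus a non-null set $A\se Y$ and a Borel injection $\fhi\colon A\to Y$ whose graph lies in $\sF\setminus\sF_0$.

After shrinking $A$, we can partition $\wt X$ modulo null sets into a countable family, indexed by a set $J$, of images of $A$ under Borel injections with graph in $\wt\sR$. This follows from Hopf's comparison of sets in the ergodic relation $\wt\sR$. In type $\mathrm{II}_1$, take $A$ of invariant probability $1/n$. In type $\mathrm{II}_\infty$, take $A$ of finite invariant measure. In type $\mathrm{III}$, any two non-null sets are equivalent.

The restrictions of $\sS_0$ to $A$ and to $\fhi(A)$ are ergodic and hyperfinite. They are therefore generated by ergodic, hence aperiodic, transformations $T_1$ and $T_2$. Put
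$$\beta_1=T_1,\qquad\beta_2=\fhi\inv T_2\,\fhi.$$
We claim that this defines an essentially free action of $F_2$ on $A$. A non-zero power of $\beta_1$ moves a point along a geodesic of $\sF_0$ of positive length. A non-zero power of $\beta_2$ moves it along an edge of $\sF\setminus\sF_0$, then a geodesic of $\sF_0$ of positive length, then another edge of $\sF\setminus\sF_0$. A non-trivial reduced word thus traces a walk whose pieces lie alternately in $\sF_0$ and outside it. Such a walk never backtracks. Since $\sF$ is acyclic, it cannot be closed, and the claim follows.

It remains to spread this action over $\wt X$. Choose a subgroup $\Lambda<F_2$ of index $|J|$ and of rank $r$ with $2\leq r\leq\aleph_0$. Let $\Lambda$ act on $A$ by sending a basis to the free family $(\beta_2^j\beta_1\beta_2^{-j})_{0\leq j<r}$. This action is essentially free and every basis element is ergodic. Its orbit relation is non-amenable by Lemma~\ref{lem:two}, applied to two basis elements. The induced action of $F_2$ on $(F_2/\Lambda)\times A$ is essentially free and ergodic. It is non-amenable because its orbit relation restricts on one copy of $A$ to that of $\Lambda$. The partition chosen above identifies $(F_2/\Lambda)\times A$ with $\wt X$ and carries the orbits into $\wt\sR$.
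\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lc}]
We use the standard facts on cross-sections, for which we refer to~\cite{FHM,AEG} and~\cite[\S4]{KPV}. The group $G$ has an essentially free mixing action on a standard probability space $\Omega$, preserving the measure. There are an identity neighbourhood $U$ and a Borel set $\Omega_0\se\Omega$ such that $G\Omega_0$ is conull and the action map $U\times\Omega_0\to\Omega$ is injective. Under this map, the measure of $\Omega$ corresponds to the product of a Haar measure with a probability measure $\nu_0$ on $\Omega_0$. The restriction of the orbit relation to $\Omega_0$ has countable classes and is non-singular. It preserves $\nu_0$ if $G$ is unimodular.

The diagonal action on $X\times\Omega$ is essentially free, and it is ergodic. If $X$ is properly ergodic, ergodicity follows from mixing by~\cite{SW}. If $X=G/H$, then $H$ is non-amenable, hence non-compact, hence ergodic on $\Omega$. The diagonal action is also non-amenable. Indeed, by~\cite{AEG}, a $G$-space $Z$ is amenable if and only if there is an equivariant conditional expectation $L^\infty(G\times Z)\to L^\infty(Z)$. Such an expectation for $X\times\Omega$ would give one for $X$ after integration over $\Omega$.

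The set $X\times\Omega_0$, endowed with $\mu\otimes\nu_0$, is a cross-section of $X\times\Omega$. Let $\sR$ be the restriction of the orbit relation to it. For a free action, ergodicity and amenability can be read on a cross-section. Thus $\sR$ is ergodic and non-amenable.

Let $(Y,\nu)$ be the Bernoulli extension of $\sR$, with the $F_2$-action given by Theorem~\ref{thm:main}. Let $\psi$ be the projection to $X$. Define $\alpha(\gamma,y)$ as the unique element of $G$ that carries the image of $y$ in $X\times\Omega_0$ to the image of $\gamma y$. This is a cocycle and $\psi(\gamma y)=\alpha(\gamma,y)\psi(y)$. If $\alpha(\gamma,y)\in U$, then $\alpha(\gamma,y)=1$ by injectivity on $U\times\Omega_0$. As the projection is injective on $\wt\sR$-classes, we get $\gamma y=y$ and hence $\gamma=1$. Finally, if $G$ is unimodular and preserves $\mu$, then $\sR$ and $\wt\sR$ preserve their probability measures.
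\end{proof}

\section{Proof of Theorem~\ref{thm:ex}}\label{sec:ex}
Our space is a non-singular Bernoulli shift built on a tree, in the spirit of~\cite{VW,AIM}. The point is to superpose infinitely many such shifts, with biases tending to zero.

Let $\Gamma=F_2$ act on the left on its Cayley tree. Let $E$ be the set of edges, oriented from $\gamma$ to $\gamma\beta_i$ for the two generators $\beta_i$. For $v\in\Gamma$ and $e\in E$, put $\eps_v(e)=1$ if $e$ points away from $v$ and $\eps_v(e)=-1$ otherwise. Then $\gamma\eps_v=\eps_{\gamma v}$, and $\eps_v$ differs from $\eps_1$ exactly on the $|v|$ edges between $1$ and $v$.

For $k\geq 1$, let $\tau_k=2^{-k-2}$ and $X_k=\{\pm1\}^E$. Let $\nu^k_v$ be the product measure on $X_k$ whose marginal at $e$ gives to $x_e$ the mass $\exp(\tau_k\eps_v(e)x_e)/(2\cosh\tau_k)$. Thus $\gamma_*\nu^k_v=\nu^k_{\gamma v}$ and
$$D^k_v(x)=\frac{\mathrm{d}\nu^k_v}{\mathrm{d}\nu^k_1}(x)=\exp\Big(\tau_k\sum_{e\in E}\big(\eps_v(e)-\eps_1(e)\big)x_e\Big).$$
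We define $(X,\mu)=\prod_k(X_k,\nu^k_1)$. As $\sum_k\tau_k=1/4$, the diagonal action is non-singular, with
$$w(x,v\inv x)=D_v(x)=\prod_kD^k_v(x),\qquad|\log D_v|\leq|v|/2.$$
It is essentially free since the marginals are bounded away from $0$ and $1$. It is not amenable by Lemma~\ref{lem:degree}\ref{pt:acyclic}, applied to the four-regular forest defined by the generators, because $1+\exp(1/2)<4$.

\begin{lem}
The action of $\Gamma$ on $X$ is ergodic.
\end{lem}

\begin{proof}
This is a Hopf-type argument; see~\cite{BKV} for general results of this kind. Let $B_n$ be the ball of radius $n$ in $\Gamma$. The formula
$$K_n(x,v\inv x)=\frac{D_v(x)}{|B_n|}\sum_{u\in B_n\cap vB_n}\Big(\sum_{v'\in uB_n}D_{v'}(x)\Big)\inv$$
defines a reversible Markov kernel: pick uniformly a ball of radius $n$ containing the current point, then pick a point of that ball according to the weights. In particular $K_n$ is a contraction of $L^1(X)$. For $u\in B_n$, the ball $uB_n$ has at least $3^n$ points, each of weight at least $\exp(-n)$. Hence $K_n(x,v\inv x)\to 0$ uniformly in $x$, for each $v$.

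Let $\sigma$ change the sign of one coordinate of one factor $X_k$. It has bounded Radon--Nikod\'ym derivative and changes each $\log D_v$ by at most one. It therefore multiplies the coefficients of $K_n$ by at most $\exp(2)<8$. If $f\geq 0$ depends on finitely many coordinates, then $f(v\inv\sigma x)=f(v\inv x)$ for $v$ outside a fixed finite set. Consequently $(K_nf)\circ\sigma\leq 8K_nf+o(1)$.

Now let $W$ be an invariant set, so that $K_n\one_W=\one_W$. Approximating $\one_W$ in $L^1$ by such functions $f$, we obtain $\one_W\circ\sigma\leq 8\cdot\one_W$ almost everywhere. Thus $W$ is invariant under every $\sigma$, and Kolmogorov's zero-one law applies.
\end{proof}

For a non-singular $\Gamma$-space $Z$ and $s\in\RR$, consider the unitary representation on $L^2(Z)$ given by
$$(\pi_s(\gamma)f)(z)=\Delta_\gamma(z)^{1/2+is}f(\gamma\inv z),$$
where $\Delta_\gamma$ is the Radon--Nikod\'ym derivative of the translate of the measure by $\gamma$. For a product of spaces, it is the tensor product of the corresponding representations.

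\begin{lem}\label{lem:regular}
For $s=\pi/(4\tau_k)$, the representation $\pi_s$ on $L^2(X_k)$ is a multiple of the regular representation.
\end{lem}

\begin{proof}
Consider the two unit vectors of $\ell^2(\{\pm1\})$ given by
$$\chi_{\pm1}(x)=(2\cosh\tau_k)^{-1/2}\exp\big(\pm\tau_k(\tfrac12+is)x\big).$$
Their scalar product is $\cos(2s\tau_k)/\cosh\tau_k=0$. Moreover $|\chi_{\eps_1(e)}|^2$ is the marginal of $\nu^k_1$ at $e$. Therefore the functions
$$\Psi_\eps(x)=\prod_{e\in E}\chi_{\eps(e)}(x_e)\big/\chi_{\eps_1(e)}(x_e)$$
form an orthonormal basis of $L^2(X_k)$, where $\eps\colon E\to\{\pm1\}$ ranges over the maps that differ from $\eps_1$ on a finite set. Since $(D^k_\gamma)^{1/2+is}=\Psi_{\eps_\gamma}$, we have $\pi_s(\gamma)\Psi_\eps=\Psi_{\gamma\eps}$.

It remains to see that $\Gamma$ permutes these maps freely. If $\gamma\eps=\eps$, then $\gamma^n\eps_1$ stays at bounded Hamming distance from $\eps_1$. This distance is $|\gamma^n|$, so $\gamma=1$.
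\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ex}]
Let $Z=X\times\Omega$, with the product probability measure. Suppose that $\sS$ is not amenable and preserves a $\sigma$-finite measure $m$, whose density $h$ is positive on the domain of $\sS$. Then the restriction of $\sS$ to some set of finite $m$-measure is not amenable. Apply Lemma~\ref{lem:Kesten} to this restriction and to the normalized measure $m$, whose cocycle is trivial. We obtain a set $A$ with $0<m(A)<\infty$ and a symmetric Markov kernel $p$ on the restriction of $\sS$ to $A$ with $\ro=\|p\|<1$. Extend $p$ by zero to the orbit relation of $Z$. This does not change its norm. Put $p_\gamma(z)=p(z,\gamma\inv z)$.

The invariance of $m$ means that $\Delta_\gamma(z)h(\gamma\inv z)=h(z)$ whenever $p_\gamma(z)>0$. Hence the vector $f_s=\one_Ah^{1/2+is}$, of squared norm $m(A)$, satisfies $p_\gamma\pi_s(\gamma)f_s=p_\gamma f_s$. Since $\sum_\gamma p_\gamma=\one_A$, there is a finite set $F\se\Gamma$ such that, for all $s$,
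\begin{equation}\label{eq:large}
\sum_{\gamma\in F}\langle p_\gamma\pi_s(\gamma)f_s,f_s\rangle=\sum_{\gamma\in F}\int p_\gamma\dd m>\ro\,m(A).
\end{equation}

We now make $p$ independent of the factor $X_k$. Write $Z=X_k\times Z_k$ and $z=(x,z')$, and define
$$p^k_\gamma(z')=\int p_\gamma(x,z')\,D^k_\gamma(x)^{1/2}\dd\nu^k_1(x).$$
We have $0\leq p^k_\gamma\leq 1$. As $k\to\infty$, the function $D^k_\gamma$ tends uniformly to $1$. Moreover $p_\gamma$ can be approximated in $L^1$ by functions involving only $\Omega$ and finitely many factors $X_j$. Hence $p^k_\gamma\to p_\gamma$ in measure. The modulus of $(\pi_s(\gamma)f_s)\overline{f_s}$ is an integrable function that does not depend on $s$. By~\eqref{eq:large}, we can thus fix $k$ such that
\begin{equation}\label{eq:norm}
\Big\|\sum_{\gamma\in F}p^k_\gamma\,\pi_s(\gamma)\Big\|>\ro\qquad\text{for all }s\in\RR.
\end{equation}

This averaging does not increase the norm of the kernel. Indeed, a change of variables shows that the matrix $P_{z'}(u,v)=p^k_{u\inv v}(u\inv z')$ on $\Gamma\times\Gamma$ is given by
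$$P_{z'}(u,v)=\int p(u\inv z,v\inv z)\,D^k_u(x)^{1/2}D^k_v(x)^{1/2}\dd\nu^k_1(x).$$
Let $\eta,\zeta\in\ell^2(\Gamma)$ be non-negative unit vectors. Since each $D^k_u$ has integral one, the Cauchy--Schwarz inequality gives
$$\sum_{u,v}\eta_uP_{z'}(u,v)\zeta_v\leq\ro\int\Big(\sum_u\eta_u^2D^k_u\Big)^{1/2}\Big(\sum_v\zeta_v^2D^k_v\Big)^{1/2}\dd\nu^k_1\leq\ro.$$
Thus $\|P_{z'}\|\leq\ro$ for almost every $z'$.

Finally, take $s=\pi/(4\tau_k)$. By Lemma~\ref{lem:regular}, the operator in~\eqref{eq:norm} is unitarily equivalent to a direct sum of copies of
$$\sum_{\gamma\in F}\lambda(\gamma)\otimes p^k_\gamma\,\pi_s(\gamma)\quad\text{on }\ell^2(\Gamma)\otimes L^2(Z_k),$$
where $\lambda$ is the left regular representation. Conjugate the latter by Fell's unitary $\delta_u\otimes f\mapsto\delta_u\otimes\pi_s(u)f$. The result is a decomposable operator over $Z_k$. At $z'$, its matrix has the entry
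$$p^k_\gamma(\gamma uz')=P_{z'}\big((\gamma u)\inv,u\inv\big)$$
in position $(\gamma u,u)$ for $\gamma\in F$, and zeros elsewhere. It is thus dominated entrywise by a re-indexed copy of $P_{z'}$, and its norm is at most $\ro$. This contradicts~\eqref{eq:norm}.
\end{proof}

\section{Remarks and questions}\label{sec:rems}

\begin{rem}\label{rem:tycho}
Let $G$ be unimodular and non-amenable, and apply Theorem~\ref{thm:lc} with $X$ a point. The formula $\gamma(g,y)=(g\alpha(\gamma,y)\inv,\gamma y)$ defines a measure-preserving $F_2$-action on $G\times Y$ that commutes with $G$. If $V$ is an identity neighbourhood with $V\inv V\se U$, then each set $gV\times Y$ meets each orbit at most once. Countably many of these sets cover $G\times Y$, so there is a fundamental domain. Thus $G\times Y$ is a tychomorphism from $F_2$ to $G$. For general $G$, one applies this to the kernel of the modular homomorphism and composes with the inclusion as in~\cite{GM}. This derivation of~\cite[Theorem~B]{GM} uses no structure theory; the route through cross-sections was taken in~\cite{BHI}.
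\end{rem}

\begin{rem}
In type $\mathrm{III}$, the two parts of Theorem~\ref{thm:main} can be merged. All non-null sets are then equivalent, so that $\sS$ can be transported to the whole of $\wt X$. Poulin~\cite{Poulin} proved that a non-amenable treeable relation of type $\mathrm{III}$ is generated by a free action of $F_2$. The action in~\ref{pt:free} can therefore be chosen to have the associated flow of $\sR$.
\end{rem}

\begin{rem}
If $\sR$ preserves no equivalent probability measure, then the interval of labels can be replaced by any non-trivial standard probability space $K$. Indeed, $\sR$ is then the product of a relation with the transitive relation on $\NN$, and $K^\NN$ is isomorphic to $[0,1]^\NN$. For Bernoulli shifts of groups, the corresponding statement lies much deeper and is due to Bowen~\cite{Bowen}.
\end{rem}

The proof of Theorem~\ref{thm:ex} uses that the extension $X\times\Omega\to X$ is a product. It does not cover general skew products.

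\begin{question}
Does every non-amenable relation have a relatively probability-preserving extension that contains a non-amenable subrelation with an equivalent invariant measure?
\end{question}

Finally, tychomorphisms were applied in~\cite{GM} to the Dixmier problem. That problem has now been solved for discrete groups~\cite{OpenAI}; see also~\cite{Alekseev}. We have not been able to settle it for locally compact groups, and the results above do not answer the two questions on unitarisability raised at the end of~\cite{GM}.

\end{document}
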